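\documentclass[a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\LCE}{\mathsf{LCE}}
\newcommand{\extract}{\mathsf{Extract}}
\newcommand{\lcp}{\mathsf{lcp}}
\newcommand{\lo}{\mathsf{lo}}
\newcommand{\polylg}{\operatorname{polylg}}
\newcommand{\E}{\mathbb{E}}

\title{Optimal Longest Common Extensions in Grammar-Compressed Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{longest common extension (LCE) query} on a string $T$ of length $N$ takes two positions and reports for how long the text reads the same from both.
We show that if $T$ is generated by a run-length straight-line program of size $n$, then $O(n)$ words suffice to answer LCE queries in $O(\lg(N/n))$ worst-case time.
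The best previous query time in this space was $O(\lg N+\lg^2\ell)$ for an answer $\ell$, with ordinary straight-line programs and fingerprints.
More generally, for every $\tau\ge2$ we achieve $O(1+\log_\tau\frac{N\lg\sigma}{n\lg N})$ time in $O(n\tau)$ words, where $\sigma$ is the alphabet size.
The data structure is built deterministically in $O(n\tau\polylg N)$ time.
We also prove a matching cell-probe lower bound for every $\tau\ge 2$ when $N^{\epsilon}\le n\le N^{1-\epsilon}$.
It holds already for random access to binary strings.
In particular, both random access and LCE queries need $\Omega(\lg N)$ time in space linear in the grammar size.
\end{abstract}

\section{Introduction}

For a string $T$ of length $N$, the \emph{longest common extension} $\LCE(i,j)$ is the largest $\ell$ such that the substrings of length $\ell$ starting at $i$ and at $j$ are equal.
A suffix tree with lowest common ancestor queries~\cite{Bender} finds it in constant time, but occupies $\Theta(N)$ words however repetitive $T$ is.
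This article concerns LCE data structures whose size is bounded by that of a grammar for $T$, namely a straight-line program (SLP) or, more generally, a run-length SLP (RLSLP).

There are two main lines of work.
The first replaces the given grammar by a locally consistent one.
Following Nishimoto et al.~\cite{NIIBT}, I~\cite{I17} used recompression to answer queries in $O(\lg N)$ time with $O(z\lg(N/z))$ words, where $z$ is the size of the LZ77 factorization.
Kempa and Kociumaka~\cite{KK23} reduced the space to $O(\delta\lg\frac{N\lg\sigma}{\delta\lg N})$, where $\delta\le z$ is the substring complexity and $\sigma$ is the alphabet size.
Every string has an RLSLP within this bound~\cite{KNP,KK23}, but the bound can exceed the size of the smallest SLP by a factor of $\Theta(\lg N)$.
The second line keeps the space at $O(n)$ for an SLP of size $n$ and searches with Karp--Rabin fingerprints.
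The best query time there is $O(\lg N+\lg^2\ell)$, due to Bille et al.~\cite{BCCG}.
In larger space, $O(\lg N/\lg\lg N)$ time is achievable with $O(\delta\lg^{4+\epsilon}N)$ words~\cite{GNP,KK26}.

More is known about random access.
It takes $O(\lg N)$ time in $O(n)$ words~\cite{BLRSSW,GJL}, and Duyster and Kociumaka~\cite{DK26} recently obtained $O(1+\log_\tau\frac{N\lg\sigma}{n\lg N})$ time in $O(n\tau)$ words.
Extending a lower bound of Verbin and Yu~\cite{VY}, they proved this optimal for $\tau\ge\lg^{\epsilon}N$ and $n\ge\lg^{2+\epsilon}N$.
For linear space, the best lower bound remained $\Omega(\lg N/\lg\lg N)$, also for LCE queries~\cite{KK26}.
Two of the questions left open in~\cite{DK26} are whether LCE queries admit a comparable trade-off, and whether random access is possible in $o(\lg N)$ time and $O(n)$ space.
We answer the first positively, and the second negatively for $N^\epsilon\le n\le N^{1-\epsilon}$.
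Table~\ref{tab} compares the upper bounds.

\begin{table}[t]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|l|}\hline
Space (words) & LCE query time & Reference\\\hline
$z\lg(N/z)$ & $\lg N$ & \cite{I17}\\\hline
$\delta\lg\frac{N\lg\sigma}{\delta\lg N}$ & $\lg N$ & \cite{KK23}\\\hline
$n$ (SLPs) & $\lg N+\lg^2\ell$ & \cite{BCCG}, randomized\\\hline
$\delta\lg^{4+\epsilon}N$ & $\lg N/\lg\lg N$ & \cite{GNP,KK26}\\\hline
$n$ & $\lg(N/n)$ & Theorem~\ref{thm:ds}, $\tau=2$\\\hline
$n\lg^{\epsilon}N$ & $\lg N/\lg\lg N$ & Theorem~\ref{thm:ds}, $\tau=\lg^\epsilon N$\\\hline
$n\tau$ & $1+\log_\tau\frac{N\lg\sigma}{n\lg N}$ & Theorem~\ref{thm:ds}\\\hline
\end{tabular}
\caption{Compressed LCE data structures, up to constant factors. In the last three rows, $n$ is the size of any RLSLP for $T$, so it can be taken as small as the space bound in any of the first three rows.}
\label{tab}
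\end{table}

Our results are as follows. The query $\extract(i,\ell)$ returns the substring of length $\ell$ starting at $i$.

\begin{theorem}\label{thm:ds}
Let $T\in[0..\sigma)^N$ be generated by an RLSLP of size $n$, let $\tau\ge2$, and put $t=1+\log_\tau\frac{N\lg\sigma}{n\lg N}$.
There is a data structure of $O(n\tau)$ words that answers $\LCE$ queries in $O(t)$ time and $\extract(i,\ell)$ in $O(t+\ell/\log_\sigma N)$ time.
The queries are deterministic and the bounds hold in the worst case.
\end{theorem}

\begin{theorem}\label{thm:build}
Given the RLSLP and $\tau$, the data structure of Theorem~\ref{thm:ds} can be built deterministically in $O(n\tau\polylg N)$ time.
\end{theorem}

\begin{theorem}\label{thm:lb}
Fix $\epsilon>0$, and let $N^\epsilon\le n\le N^{1-\epsilon}$ and $\tau\ge2$.
Suppose that a data structure stores every binary string of length $N$ that has an SLP of size at most $n$ in $n\tau$ cells of $\Theta(\lg N)$ bits.
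If it answers $\LCE$ queries, or just $\extract(i,1)$ queries, with error probability at most $1/3$, then it makes $\Omega(\lg N/\lg\tau)$ probes per query in the worst case.
This remains true for strings with $\delta=O(n/\lg N)$.
\end{theorem}

So for $N^\epsilon\le n\le N^{1-\epsilon}$, the optimal LCE query time in $O(n\tau)$ words is $\Theta(1+\lg N/\lg\tau)$ for every $\tau\ge2$.
By the last sentence of Theorem~\ref{thm:lb}, logarithmic time is also necessary in the space bound of~\cite{KK23}.
For binary strings and other values of $n\ge\lg^{2+\epsilon}N$, the lower bound of~\cite{DK26} shows that Theorem~\ref{thm:ds} is optimal whenever $\tau\ge\lg^\epsilon N$.

The LZ77 factorization can be converted deterministically, in $O(\delta\polylg N)$ time, into an RLSLP of size $O(\delta\lg\frac{N\lg\sigma}{\delta\lg N})$~\cite{KK23}. This gives the following.

\begin{corollary}
Given the LZ77 factorization of $T$ and $\tau\ge2$, we can build in $O(\delta\tau\polylg N)$ time a data structure of $O(\tau\delta\lg\frac{N\lg\sigma}{\delta\lg N})$ words that answers $\LCE$ queries in $O(1+\log_\tau\frac{N\lg\sigma}{\delta\lg N})$ time.
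\end{corollary}

Three things are not achieved here.
Our construction is slower, by a polylogarithmic factor, than the $O(n\lg(N/n))$-time construction of the larger structure in~\cite{I17}.
For $\tau=\lg^{o(1)}N$ we have no matching lower bound when $n=N^{o(1)}$ or $n=N^{1-o(1)}$.
Finally, we do not reach $O(z)$ space, which is open even for random access.

We use several known ideas.
Pointers to leftmost occurrences come from block trees~\cite{BlockTrees}.
Section~\ref{sec:hosts} adapts the synchronizing-set approach to LCE queries~\cite{KK19}, using the restricted form~\cite{KRRW} of Je\.z's recompression~\cite{JezApprox,JezFCPM}.
Lemma~\ref{lem:jump} combines Euler tours of changing forests~\cite{HK} with fractional cascading~\cite{CG}, in the manner of the move structure~\cite{NT}.
The lower bound uses cell sampling~\cite{PTW,Larsen}, list decoding of the Hadamard code~\cite{GL}, and the standard spectral analysis of expander walks~\cite{HLW}.
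What is new in the upper bound is that the surroundings of phrase boundaries are stored only $O(n)$ times in total, rather than once per boundary and scale.
At the other scales they are recognized through leftmost occurrences and shared between boundaries.
What is new in the lower bound is a family of grammars with $\Theta(\lg N)$ bits of entropy per rule, a constant fraction of which is revealed by any $N^{-c}$ fraction of the relevant characters, for a small constant $c>0$.

\section{Preliminaries}

Positions start at $0$, and $T[a..b)$ is the substring on the interval $[a..b)$.
We write $[m]=[0..m)$, $\lg x=\max(1,\log_2x)$ and $\log_\tau x=\lg x/\lg\tau$.
The length of the longest common prefix of $U$ and $V$ is $\lcp(U,V)$.
By the periodicity lemma~\cite{FW}, a string of length at least $q+q'$ with periods $q$ and $q'$ has period $\gcd(q,q')$.
The substring complexity $\delta$ is the maximum over $k$ of the number of distinct substrings of length $k$ divided by $k$.
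We assume $2\le\sigma\le N^{O(1)}$ and a word RAM with words of $\Theta(\lg N)$ bits.

An \emph{SLP} is an acyclic grammar with one rule per variable, of the form $X\to c$ or $X\to YZ$.
An \emph{RLSLP} may also have rules $X\to Y^d$ with $d\ge2$.
The size is the number of variables.
We only need the factorization that such a grammar induces.

\begin{definition}
A factorization of $T$ into \emph{phrases}, whose endpoints are called \emph{boundaries}, is \emph{aligned} if every phrase $T[a..b)$ is one of the following:
a single character;
a \emph{copy}, equal to $T[a'..b')$ for boundaries $a'<b'\le a$;
or a \emph{repetition}, equal to a power of $T[a'..a)$ for a boundary $a'<a$.
The \emph{period} of a repetition is $q=a-a'$.
\end{definition}

Without repetitions, this is the LZ-Begin-End factorization of Shibata et al.~\cite{LZBE}.
Theorems~\ref{thm:ds} and~\ref{thm:build} hold for every aligned factorization with at most $n$ phrases, and the next standard lemma reduces RLSLPs to this case.

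\begin{lemma}
An RLSLP of size $n$ yields, in $O(n)$ time, an aligned factorization with at most $n$ phrases.
\end{lemma}
\begin{proof}
Traverse the derivation tree in preorder, and make a node a leaf if its variable has appeared before or derives a single character.
At the first node of a rule $X\to Y^d$, merge the last $d-1$ children into one leaf.
The resulting tree is binary and has fewer than $n$ internal nodes.
Each leaf is a character, a copy of an earlier node, or a power of its left sibling, and every node spans whole leaves.
\end{proof}

In Sections~\ref{sec:ds} and~\ref{sec:build} we append infinitely many copies of a new character $\#$ to $T$.
They form one single-character phrase and one infinite repetition of period $1$.
This does not change $\LCE(i,j)$ for distinct $i,j<N$.
Intervals that would start before position $0$ are cut off at $0$.
Let $\lo(U)$ be the start of the leftmost occurrence of a substring $U$, and call $[a..b)$ \emph{leftmost} if $\lo(T[a..b))=a$.

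\begin{fact}\label{fact:left}
An interval that contains a leftmost interval is leftmost.
If $[a..b)$ is leftmost and $b-a\ge2$, then there is a boundary $\gamma$ with $a<\gamma<b$.
\end{fact}
Indeed, an earlier occurrence of a string contains an earlier occurrence of each of its substrings, and every substring of a copy or of a repetition occurs earlier.

\section{LCE data structure of grammar size}\label{sec:ds}

In this section we prove Theorem~\ref{thm:ds}.
The data structure has $O(t)$ levels, on which it handles substrings of geometrically increasing lengths.
Sections~\ref{sec:levels}--\ref{sec:views} show how to represent such a substring in $O(1)$ words and how to pass to the next lower level.
Sections~\ref{sec:hosts} and~\ref{sec:step} show how to compare two represented substrings in constant time, up to the precision of their level.

\subsection{Levels and hosts}\label{sec:levels}

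We may assume that $\tau$ is an integer and $\tau\le N$. Put
\[
\theta=\max(64,\tau),\qquad r_k=\Bigl\lceil\frac{\lg N}{\lg\sigma}\Bigr\rceil\theta^k,\qquad L_k=32\,r_{k+1},
\]
so that $2L_k\le r_{k+2}$.
Let $K\ge0$ be the least integer with $r_K\ge N/n$. Then $K=O(t)$. The levels are $0,\dots,K$.

For a boundary $\gamma$, let $\kappa(\gamma)$ be the least $k\in[1..K)$ for which $[\gamma-r_k..\gamma+r_k)$ is leftmost, and let $\kappa(\gamma)=K$ if there is none.
We call $\gamma$ \emph{$k$-sharp} if $\kappa(\gamma)\le k<K$.
By Fact~\ref{fact:left}, the interval $[\gamma-r_k..\gamma+r_k)$ is then leftmost.

Each level has a set of intervals called \emph{hosts}, of two kinds.
For $1\le k<K$, the \emph{periodic hosts} of level $k$ are the repetitions of period at most $r_k$ and length greater than $2L_k$.
They need no storage beyond the phrase itself.
The other hosts are the following \emph{blocks}, for which we will store tables.
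\begin{itemize}
\item[(B0)] Level $K$ has the single block $[0..N+64r_K)$.
\item[(B1)] For each boundary $\gamma$ and each $k\in\{\kappa(\gamma)-2,\kappa(\gamma)-1\}$ with $k\ge0$, level $k$ has the block $[\gamma-2L_k..\gamma+2L_k)$.
\item[(B2)] For each repetition $[a..b)$ of period $q$, let $k\ge0$ be least with $q\le r_{k+1}$. If $k<K$, then level $k$ has the block $[a..a+2L_k)$.
\item[(B3)] Lemma~\ref{lem:sides} adds $O(n)$ blocks, each of length at most $2L_k$ on its level $k$.
\end{itemize}
There are thus $O(n)$ blocks on all levels together, and a block of level $k<K$ has length $O(\theta r_k)$.

\subsection{The two sides of a boundary}

We want every boundary to know, on every level, hosts that contain the text on its two sides.
A table of these would take $\Theta(nK)$ words.
The next lemma lets us walk down the levels without it.

Suppose that on each level $k\in[1..K)$, every element $v$ of a set has an \emph{instruction}.
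It is either to \emph{stop} with some label, or to \emph{jump} to another element with some weight.
Labels and sums of weights take $O(1)$ words, and the jumps of each level are acyclic.
The \emph{outcome} of $(v,k)$ consists of the label of the stop reached from $v$ and the total weight of the jumps taken.

\begin{lemma}\label{lem:jump}
Let $C$ be the number of pairs $(v,k)$ such that the instructions of $v$ on levels $k$ and $k-1$ differ.
We can assign to every pair $(v,k)$ a \emph{handle} of $O(1)$ words that contains its outcome, so that a structure of $O(C+1)$ words turns the handle of $(v,k)$ into that of $(v,k-1)$ in $O(1)$ time.
\end{lemma}
\begin{proof}
Consecutive levels with identical instructions share their handles, and we record at which level the next change happens.
So we may assume that $c_k\ge1$ elements \emph{change} their instruction between levels $k$ and $k-1$.

Form a tree on each level by making $v$ a child of its jump target, or of an artificial root if $v$ stops.
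Order siblings by a fixed order of the elements.
Let $E_k$ be the Euler tour of this tree, with an opening and a closing token for every element.
We obtain $E_{k-1}$ from $E_k$ by first moving every changed element to the artificial root, and then moving each to its new parent.
No cycle arises, since the jumps present at any moment all belong to one of the two levels.
A move relocates one contiguous part of the tour and so separates at most three adjacent pairs of tokens.
Cut $E_k$ at all pairs that get separated, and also before the opening token and after the closing token of every changed element.

This gives at most $8c_k+1$ intervals, each of which reappears contiguously in $E_{k-1}$.
All tokens of an interval have the same nearest changed ancestor $u$ (an element counts as its own ancestor), or have none.
If they have none, their outcomes do not change.
Otherwise their paths to $u$ are the same on both levels.
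Hence their new label is the new label of $u$, and their weight changes by the same amount as that of $u$.
So $O(1)$ words per interval suffice to update both the rank of a token in the tour and its outcome.

It remains to find the interval of $E_{k-1}$ that contains the new rank.
We refine the partitions from the lowest level upwards, starting with a single interval.
Once $E_{k-1}$ has been partitioned into $m_{k-1}$ intervals, take the first token of every second one, and cut $E_k$ before these tokens too.
Now the image of an interval of $E_k$ meets at most two intervals of $E_{k-1}$, and we store pointers to them.
From $m_k\le8c_k+1+m_{k-1}/2$ we get $\sum_km_k=O(C+1)$.
The handle of $(v,k)$ consists of the outcome, the rank of the opening token of $v$ in $E_k$, and a pointer to the interval containing it.
\end{proof}

\begin{lemma}\label{lem:sides}
With $O(n)$ words and $O(n)$ additional blocks, we can assign to every boundary $\gamma$ and level $k\in[1..K)$ a handle of $O(1)$ words that supports the following in $O(1)$ time.
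\begin{enumerate}
\item[(a)] If $k\ge2$, compute the handle of $\gamma$ on level $k-1$.
\item[(b)] Given a subinterval of $[\gamma-2L_k..\gamma-r_k)$ or of $[\gamma+r_k..\gamma+2L_k)$, find an interval with the same content inside a host of level $k$.
\end{enumerate}
\end{lemma}
\begin{proof}
We treat the right side first. Fix $k$ and write $r=r_k$ and $L=L_k$.
Call a phrase \emph{long} if its length exceeds $2L$.
The boundary $a$ at which the phrase $[a..b)$ starts receives the first applicable instruction below.
\begin{enumerate}
\item If $b-a\le r$, jump to $b$ with weight $b-a$.
\item If the phrase is a long copy, or a long repetition of period greater than $2L$, jump to $a'$ with weight $0$.
\item If the phrase is a periodic host, stop at this host.
\item Otherwise create the block $[a..a+2L)$ and stop at it.
\end{enumerate}
The label of a stop consists of the boundary and the host.
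In case~4, the length or the period of the phrase lies in $(r_k..r_{k+2}]$, so this case occurs on at most four levels per phrase.

We now turn some jumps into instructions of type~4, so that no cycles remain and every path has weight at most $r$.
Let $w_k$ be the total weight of the jumps on level $k$.
A jump of type~1 moves right by its weight, and a jump of type~2 moves left by more than $2L$.
So every cycle has weight greater than $r$.
The cycles are disjoint, and converting one jump on each creates at most $w_k/r$ blocks.
Next, process the resulting forest from the leaves towards the roots, and convert a jump whenever it ends a path of weight greater than $r$ whose earlier jumps are unconverted.
The paths responsible for different conversions share no jump, so this also creates at most $w_k/r$ blocks.
Only phrases $f$ with $|f|\le r_k$ contribute to $w_k$, and therefore
\[
\sum_k\frac{w_k}{r_k}\le\sum_f\ \sum_{k:\,r_k\ge|f|}\frac{|f|}{r_k}=O(n).
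\]
Hence $O(n)$ blocks are created in total.
Each block causes at most two changes of instruction between adjacent levels.
Apart from these, the instruction of a boundary changes $O(1)$ times, because it is determined by comparing the length and the period of one phrase with $r_k$ and $2L_k$.
Thus Lemma~\ref{lem:jump} applies with $C=O(n)$, which gives~(a).

A jump from $a$ to $v$ with weight $s$ satisfies $T[a+s..a+2L)=T[v..v+2L-s)$.
By induction, the same holds for a path of total weight $s$.
If the path ends in a stop at $v$, then $s\le r$ and the host contains $[v..v+2L)$. This gives~(b).

For the left side, consider the boundary $b$ at which the phrase $[a..b)$ ends.
In case~1 it jumps to $a$ with weight $b-a$.
In case~2 it jumps with weight $0$, to $b'$ for a copy and to $a$ for a repetition.
Case~3 is unchanged, and case~4 creates $[b-2L..b)$.
The boundary $0$ always stops with an empty label.
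A jump to $v$ with weight $s$ now satisfies $T[b-2L..b-s)=T[v-2L+s..v)$, and the rest of the argument is the same.
The handle of $\gamma$ is the pair of handles for its two sides.
\end{proof}

\subsection{Views}\label{sec:views}

\begin{definition}
A \emph{$k$-view} of a string $U$ consists of a position $p$ with $U=T[p..p+|U|)$ and one of the following.
\begin{itemize}
\item A host of level $k$ that contains $[p..p+|U|)$. This is a \emph{host view}.
\item A $k$-sharp boundary $\gamma$ with $[p..p+|U|)\subseteq[\gamma-2L_k..\gamma+2L_k)$, together with its handle on level $k$.
This is a \emph{cut view}, and $[\gamma-r_k..\gamma+r_k)$ is its \emph{zone}.
\end{itemize}
\end{definition}

A view takes $O(1)$ words, and it yields a view of any substring of $U$ by changing $p$.
If the interval of a cut view avoids the zone, Lemma~\ref{lem:sides}(b) converts it into a host view.
On levels $0$ and $K$, all views are host views in blocks.

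\begin{lemma}\label{lem:exists}
For $1\le k\le K$, every substring of length $2L_{k-1}$ has a $(k-1)$-view.
\end{lemma}
\begin{proof}
By Fact~\ref{fact:left}, its leftmost occurrence has a boundary $\gamma$ inside, so it lies in $[\gamma-2L_{k-1}..\gamma+2L_{k-1})$.
As $2L_{k-1}\le r_{k+1}$, the interval $[\gamma-r_{k+1}..\gamma+r_{k+1})$ is leftmost, and so $\kappa(\gamma)\le k+1$.
If $\kappa(\gamma)\le k-1$, we have a cut view.
Otherwise $k-1\in\{\kappa(\gamma)-2,\kappa(\gamma)-1\}$, and the occurrence lies in a block of type (B1).
\end{proof}

A block $[u..v)$ of level $k$ stores the following tables.
\begin{itemize}
\item[(T1)] If $k\ge1$: a $(k-1)$-view of $T[x..x+2L_{k-1})$ for each $x=u,u+L_{k-1},u+2L_{k-1},\dots$ below $v$.
\item[(T2)] If $k\ge1$: the value $\lo(T[x..x+9r_k))$ for each $x=u,u+r_k,u+2r_k,\dots$ below $v$.
\item[(T3)] If $k=0$: the string $T[u..v)$, with $\Theta(r_0)$ characters packed in each word.
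\end{itemize}

\begin{lemma}\label{lem:down}
For $1\le k\le K$, a $k$-view of a string of length $L_{k-1}$ can be turned into a $(k-1)$-view of it in $O(1)$ time.
\end{lemma}
\begin{proof}
For a view in a block, the string is a substring of an entry of (T1).

Consider a view in a periodic host $[a..b)$ of period $q$.
If $k\ge2$ and $q\le r_{k-1}$, this is also a host of level $k-1$.
Otherwise (B2) gives the block $[a..a+2L_{k-1})$ on level $k-1$.
Replacing $p$ by $a+((p-a)\bmod q)$ moves the occurrence into this block, since $q\le r_k\le L_{k-1}$.

Finally, consider a cut view.
If it avoids the zone, we convert it into a host view and proceed as above.
Otherwise its interval lies in $[\gamma-2L_{k-1}..\gamma+2L_{k-1})$.
If $\gamma$ is $(k-1)$-sharp, we keep $p$ and update the handle.
If not, then $\kappa(\gamma)=k$, and the interval lies in a block of type (B1) on level $k-1$.
\end{proof}

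\subsection{Extending a match inside hosts}\label{sec:hosts}

The next lemma is the restricted recompression of Kociumaka et al.~\cite{KRRW}.
We include the proof because Section~\ref{sec:build} runs it on a grammar.

\begin{lemma}\label{lem:pieces}
For every string $S$ and integer $r\ge1$, there is a factorization of $S$ into $O(1+|S|/r)$ \emph{pieces} with two properties.
\begin{enumerate}
\item[(i)] Every piece longer than $r$ has a period of at most $r$.
\item[(ii)] If $S[x-r..x+r)=S[y-r..y+r)$, with both intervals inside $S$, then a piece starts at $x$ if and only if a piece starts at $y$.
\end{enumerate}
\end{lemma}
\begin{proof}
Start with single characters as pieces, each named by a letter.
Let $\lambda_h=(8/7)^h$, and let $H$ be the largest integer with $14\lambda_H\le r$.
If $r<14$, the initial factorization already works.
Otherwise we run the phases $h=0,\dots,H-1$.
In phase $h$, a letter is \emph{active} if its piece has length at most $\lambda_h$, and there are two steps.
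The first merges every maximal run of two or more equal active letters.
After it, adjacent active letters are distinct.
The second splits the active letters into a left and a right class, so that at least a quarter of the adjacent active pairs are left--right pairs, and merges these pairs.
The greedy algorithm for directed cuts finds such a split~\cite{JezApprox,I17}.
Within a step, equal runs or pairs receive the same fresh letter.

Let $m_h$ be the number of pieces before phase $h$.
At most $|S|/\lambda_h$ pieces are inactive, so
$m_{h+1}\le\frac34m_h+\frac14+\frac{|S|}{2\lambda_h}$.
By induction $m_h\le1+4|S|/\lambda_h$, and $\lambda_H>r/16$ gives the bound on the number of pieces.
A merged pair has length at most $2\lambda_H\le r$, and a merged run has a period of at most $\lambda_H$. This proves~(i).

No step has merged across the ends of a current piece, so by induction its history, and hence its letter, is determined by its content.
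Whether a step of phase $h$ merges two neighbors therefore depends only on whether both have length at most $\lambda_h$ and, if so, on their contents.
Consequently, if (ii) holds with radius $\alpha$ in place of $r$ before the step, it holds with radius $\alpha+\lfloor\lambda_h\rfloor$ after it.
The final radius is at most $1+2\sum_{h<H}\lambda_h\le14\lambda_H\le r$.
\end{proof}

\begin{lemma}\label{lem:long}
For every string $S$ and integer $r\ge1$, there is a structure of $O(1+|S|/r)$ words that, without access to $S$, returns $\LCE_S(x,y)$ in $O(1)$ time whenever this value is at least $5r$.
\end{lemma}
\begin{proof}
Take the factorization of Lemma~\ref{lem:pieces}.
For each piece longer than $r$, fix a period $q\le r$.
Its \emph{reach} is the end of its longest extension to the right that has period $q$.
We sample the starts of all pieces, all reaches, and $|S|$.
We store the lexicographic ranks of the sampled suffixes in a static dictionary~\cite{HMP}, and the $\lcp$ values of lexicographic neighbors in a range minimum structure~\cite{Bender}.
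This gives the LCE of two sampled positions in $O(1)$ time.
For each multiple of $r$, we also store the first start of a piece at or after it (or $|S|$), and the reach of the piece containing it, if defined.

Let $s$ be the start stored for the first multiple of $r$ that is at least $x+r$.
If $s\le x+4r$, then by (ii) a piece also starts at $s+y-x$, and the answer is $s-x+\LCE_S(s,s+y-x)$.
Otherwise no piece starts in $[x+2r..x+4r]$, and by (ii) none starts in $[y+2r..y+4r]$.
So the equal strings $S[x+2r..x+4r)$ and $S[y+2r..y+4r)$ lie inside pieces longer than $r$, whose reaches $e_x$ and $e_y$ we look up.
By the periodicity lemma, the periods of the two pieces define the same infinite continuation of this common string.
If $e_x-x\ne e_y-y$, the answer is the smaller of these two numbers.
Otherwise it is $e_x-x+\LCE_S(e_x,e_y)$.
\end{proof}

For each level $k$ that has a block, let $S_k$ be the concatenation of the contents of its blocks.
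We store the structure of Lemma~\ref{lem:long} for $S_k$ and $r_k$.
Every block points to it and knows its own offset in $S_k$.

\begin{lemma}\label{lem:hosts}
Given host views on level $k$ of strings $U,V$ of equal length with $\lcp(U,V)\ge6r_k$, we can compute $\lcp(U,V)$ in $O(1)$ time.
\end{lemma}
\begin{proof}
If both hosts are blocks, apply Lemma~\ref{lem:long} and cap the result at $|U|$.
If both are periodic, then $U=V$ by the periodicity lemma.
Otherwise, say $U$ has period $q\le r_k$ and $V$ starts at position $y$ of $S_k$.
Then $\LCE_{S_k}(y,y+q)\ge5r_k$, and the answer is $\min(|U|,\,q+\LCE_{S_k}(y,y+q))$.
\end{proof}

\subsection{Comparing two views}\label{sec:step}

We store nothing about the content of a zone.
A match can nevertheless be carried across it, because a string containing the zone has its leftmost occurrence at a known position.

\begin{lemma}\label{lem:step}
Let $k<K$. Given $k$-views of strings $U,V$ of length $L_k$ with $\lcp(U,V)\ge12r_k$, we can compute in $O(1)$ time a number $d$ with $12r_k\le d\le\lcp(U,V)$ such that
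\[
d\ge L_k/2\qquad\text{or}\qquad\lcp(U,V)<d+12r_k.
\]
\end{lemma}
\begin{proof}
Write $r=r_k$ and $L=L_k$, and let $p_U,p_V$ be the positions of the views.
All intervals below are offsets within $U$ and $V$.
If the view of $U$ is a cut view with boundary $\gamma$, we say that $U$ has a \emph{cut} at $c=\gamma-p_U$, with zone $[c-r..c+r)$, and likewise for $V$.
There are at most two cuts.
We start with $d=12r$ and maintain $d\le\lcp(U,V)$.
While $d<L/2$, we apply one of the following two moves.

\emph{Move 1: no cut $c$ satisfies $c-r\le d<c+7r$.}
Let $d'$ be the minimum of $L$ and of the values $c-r$ that exceed $d$.
The interval $[d-6r..d')$ avoids all zones, so both strings have host views on it, and they agree on its first $6r$ characters.
Apply Lemma~\ref{lem:hosts}.
If it finds a mismatch, return its offset, which is $\lcp(U,V)$.
Otherwise set $d=d'$.

\emph{Move 2: some cut $c$, say of $U$, satisfies $c-r\le d<c+7r$.}
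Let $I=[c-2r..c+8r)$.
Note that $[c-4r..c+10r)\subseteq[0..d+11r)\subseteq[0..L)$.
There are three cases.
\begin{enumerate}
\item The zone of a cut of $V$ meets $I$.
Then both zones lie in $[c-4r..c+10r)$.
If $p_U=p_V$, then $U=V$ and we return $L$.
Otherwise consider the view with the larger position.
Its zone is leftmost in $T$, so the other string cannot agree with it there.
Hence $\lcp(U,V)<d+11r$, and we return $d$.
\item On $I$, the string $V$ has a view in a periodic host, of period $q\le r$.
If $U$ and $V$ agreed on $I$, the content of the zone of $U$ would also occur $q$ positions earlier in $T$, which is impossible.
So there is a mismatch in $I$, and we return $d$.
\item On $I$, the string $V$ has a view in a block.
Table (T2) contains $\lo(V[x..x+9r))$ for an offset $x$ with $c-2r<x\le c-r$.
The interval $[x..x+9r)$ lies in $I$ and contains $[c-r..c+7r)$.
In particular it contains the zone of $U$, so $\lo(U[x..x+9r))=p_U+x$ by Fact~\ref{fact:left}.
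Thus $U$ and $V$ agree on this interval if and only if the table entry equals $p_U+x$.
If it does, set $d=c+7r$. If not, there is a mismatch in $I$, and we return $d$.
\end{enumerate}
When $d\ge L/2$, we return $d$.
Move~2 is applied at most once per cut, and Move~1 is followed by Move~2 or by termination.
So there are $O(1)$ moves.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:ds}}

\begin{proof}[Proof of Theorem~\ref{thm:ds}]
A block of level $k$ and length $m$ accounts for $O(1+m/r_k)$ words in (T1)--(T3) and in the structure for $S_k$.
This is $O(n)$ for the block of level $K$, and $O(\theta)$ for each of the $O(n)$ other blocks.
The phrases, the pointers from phrases and boundaries to their blocks, and the structure of Lemma~\ref{lem:sides} take $O(n)$ words.
Handles are stored only inside the views of (T1), and the numbers $r_k$ are computed during the query.
The total is $O(n\tau)$ words.

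Consider a query $\LCE(i,j)$ with $i\ne j$.
Starting from the block of level $K$ and applying Lemma~\ref{lem:down}, we compute $k$-views of $T[i..i+L_k)$ and $T[j..j+L_k)$ for $k=K-1,\dots,0$.
On level $0$ we can compare $12r_0$ characters in $O(1)$ time using (T3).
We do so at $i$ and $j$, and finish if there is a mismatch.

Otherwise we apply Lemma~\ref{lem:step} to the views on levels $k=0,1,\dots$ as long as it returns $d\ge L_k/2$.
Such an answer shows that $\LCE(i,j)\ge16r_{k+1}$, which is enough for the next level.
If we reach level $K$, Lemma~\ref{lem:long} gives the answer, because the first mismatch lies within the block of that level.

If we do not, then on some level $k$ we have views of strings $U,V$ and a number $d<L_k/2$ such that the first mismatch is at an offset in $[d..d+12r_k)$.
If $k=0$, we find it with (T3).
If $k\ge1$, we take the substrings of length $L_{k-1}$ at offset $d-12r_{k-1}$ in $U$ and $V$, and compute their $(k-1)$-views.
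Their $\lcp$ is at least $12r_{k-1}$ and less than $13r_k<L_{k-1}/2$.
So Lemma~\ref{lem:step} puts us in the same situation on level $k-1$.
Each level is visited at most three times, and the query takes $O(K+1)=O(t)$ time.

For $\extract(i,\ell)$, on each level $k<K$ we cover $[i..i+\ell)$ by $\lceil\ell/L_k\rceil$ consecutive intervals of length $L_k$ starting at $i$.
Each lies inside an interval of the level above, or inside the block of level $K$.
We compute all their views by Lemma~\ref{lem:down} and copy the characters from (T3).
This takes $O(K+1+\ell/r_0)$ time.
\end{proof}

\section{LCE data structure built in compressed time}\label{sec:build}

In this section we prove Theorem~\ref{thm:build}.
We write $\tilde O$ to hide factors of $\polylg N$.
All intervals used in Section~\ref{sec:ds} lie in a prefix of the extended text of length $N^{O(1)}$, and we work with that prefix.
We rely on three deterministic results.
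An \emph{LZ77-like} factorization is one in which each phrase is a character or has an earlier occurrence. Aligned factorizations are of this kind.
\begin{itemize}
\item[(R1)] From an LZ77-like factorization with $m$ phrases, one can build in $O(m\lg^4N)$ time a structure that, given an occurrence of a substring, returns its leftmost occurrence in $O(\lg^3N)$ time~\cite[Theorem~6.11]{KK20}.
\item[(R2)] An LZ77-like factorization with $m$ phrases, none overlapping its earlier occurrence, can be converted in $\tilde O(m)$ time into an SLP of size $\tilde O(m)$ and height $O(\lg N)$~\cite{Rytter}.
\item[(R3)] From an SLP of size $m$, one can build in $\tilde O(m)$ time a structure that answers LCE queries and returns single characters in $O(\lg N)$ time~\cite{I17}.
\end{itemize}

\subsection{Computing the pieces on a grammar}

\begin{lemma}\label{lem:simulate}
Given $r$ and an SLP of size $m$ and height $O(\lg N)$ for a string $S$ of length $N^{O(1)}$, the structure of Lemma~\ref{lem:long} can be built in $\tilde O(m+|S|/r)$ time.
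\end{lemma}
\begin{proof}
We run the phases of Lemma~\ref{lem:pieces} on the SLP as in~\cite{JezFCPM} and~\cite[Section~4.1]{I17}.
The only difference is that inactive letters are left alone.
We maintain a grammar for the current sequence of letters.
It uses the original variables, and each right-hand side contains letters and at most two variables.
For each letter we record its length, and for a merged run also the length of its repeated letter.

Before a run step, we process the variables other than the start variable bottom-up.
If the expansion of a variable begins or ends with an active letter, we remove the maximal run of this letter there, and insert it in run-length encoded form beside every occurrence of the variable.
Variables that become empty are deleted.
Every run to be merged now lies within one right-hand side, and we assign the fresh letters by sorting.

Before a pair step, we compute for every variable its first letter, its last letter, and its number of occurrences in the derivation tree.
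These give the frequency of each adjacent pair of active letters, from which the greedy algorithm chooses the two classes.
We then move out of each variable, in the same way, a first letter of the right class and a last letter of the left class.
Every pair to be merged now lies within one right-hand side.

Each of the $O(\lg N)$ steps adds $O(m)$ symbols to the grammar, so all steps together take $\tilde O(m)$ time.
Expanding the final grammar lists the $O(1+|S|/r)$ pieces, with periods for the long ones, in $O(\lg N)$ time each.
Using (R3) on $S$, we compute each reach with one LCE query, sort the sampled suffixes, and compute the $\lcp$ values of neighbors.
The dictionary~\cite{HMP}, the range minimum structure, and the table for multiples of $r$ are then built deterministically in near-linear time.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:build}}

\begin{proof}[Proof of Theorem~\ref{thm:build}]
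We compute the aligned factorization and build (R1) on it.
By repeated doubling, each repetition splits into $O(\lg N)$ phrases that do not overlap their sources.
So (R2) gives an SLP of size $\tilde O(n)$ for $T$, on which we build (R3).

Each value $\kappa(\gamma)$ takes at most $K$ queries to (R1), and these values determine the blocks (B1).
The blocks (B2) are read off the phrases.
The instructions and blocks of Lemma~\ref{lem:sides}, and the tours, partitions and handles of Lemma~\ref{lem:jump}, are computed as in their proofs in $\tilde O(n)$ time per level.
We keep all $O(nK)$ handles until the construction ends.

Each of the $O(n\tau)$ entries of (T1) and (T2) takes one query to (R1).
An entry of (T1) also takes a binary search for the boundary $\gamma$ of Lemma~\ref{lem:exists}.
The tables (T3) contain $O(n\tau r_0)$ characters, which we obtain from (R3).

Finally, every block is a substring of $T$, and hence a concatenation of $O(\lg N)$ variables of its SLP.
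So each $S_k$ has an SLP of size $\tilde O(n)$ and height $O(\lg N)$, and Lemma~\ref{lem:simulate} applies.
Since $K=O(\lg N)$ and $\sum_k|S_k|/r_k=O(n\tau)$, the total time is $\tilde O(n\tau)$.
\end{proof}

\section{Lower bound}

In this section we prove Theorem~\ref{thm:lb}.
The notation is independent of the previous two sections.
We assume that $N$ is large, and constants may depend on $\epsilon$.
The hard strings list the outputs of a layered program made of random permutations.
We show that even a small fraction of the outputs reveals much about the permutations, whereas a fast data structure would let a small set of cells determine such a fraction.

\subsection{The hard strings}

Let $\beta=8^{24}$, let $W$ be the largest power of $4$ that is at most $N^{\epsilon/3}$, and let $D=\lfloor\lg W/\lg(4\beta)\rfloor=\Theta(\lg N)$.
Let $R$ be the largest power of $4$ with $C_0DRW\le n$, for a sufficiently large constant $C_0$.
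The set of \emph{states} is $\Omega=[R]\times[W]$.
Its size is $M=RW=\Theta(n/\lg N)$, and we have $R\ge W$ and $16^D\le\sqrt W$.

By the Margulis--Gabber--Galil theorem~\cite[Theorem~8.2]{HLW}, for every $s$ there are eight permutations of $\mathbb Z_s^2$ whose average is a symmetric operator with all nontrivial eigenvalues at most $5\sqrt2/8$ in absolute value.
Taking all compositions of twelve of them brings this bound below $1/4$.
We do this on $[R]$ and on $[W]$ and take all pairs.
The result is a family of permutations $G_a$ of $\Omega$, for $a\in[\beta]$, each acting on the two coordinates separately.
For functions on $\Omega$, put
\[
\|\varphi\|^2=\E_\omega\,\varphi(\omega)^2,\qquad (A\varphi)(\omega)=\E_a\,\varphi(G_a\omega).
\]
Then $\|A\varphi\|\le\|\varphi\|$ and $\|A\varphi-\E\varphi\|\le\frac14\|\varphi\|$.
By the triangle inequality,
\begin{equation}\label{eq:exp}
\|\mathbf 1_Y\cdot A\varphi\|\le\tfrac12\|\varphi\|\qquad\text{whenever }|Y|\le M/16.
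\end{equation}

An \emph{input} $\pi$ consists of a permutation $\pi_{d,h}$ of $[W]$ for every \emph{layer} $d\in[1..D]$ and every $h\in[R]$.
Write $\Pi_d(h,y)=(h,\pi_{d,h}(y))$.
A \emph{path} is a tuple $P=(\omega_1,b_1,a_1,\dots,b_D,a_D)$ with $\omega_1\in\Omega$, $b_d\in\{0,1\}$ and $a_d\in[\beta]$.
Under $\pi$, it visits the states
\[
\omega_{d+1}=G_{a_d}\bigl(\Pi_d^{\,b_d}(\omega_d)\bigr).
\]
Their first coordinates do not depend on $\pi$.
The \emph{output} $y_\pi(P)$ is the second coordinate of $\omega_{D+1}$.
We identify $[W]$ with $\mathbb F_2^{\lg W}$.

\begin{lemma}\label{lem:hard}
For every input $\pi$ there is a binary string $T_\pi$ of length $N$, with $T_\pi[0]=0$, an SLP of size at most $n$, and $\delta=O(n/\lg N)$, that has the following property.
For every path $P$ and every $j\in[W]$, the inner product $\langle y_\pi(P),j\rangle$ appears in $T_\pi$ at a position that depends only on $P$ and $j$.
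\end{lemma}
\begin{proof}
Put $\ell_d=(4\beta)^{D+1-d}W$.
Let $X_{D+1,(h,y)}$ be the Hadamard codeword of $y$, whose $j$th bit is $\langle y,j\rangle$.
For $d\le D$, let $X_{d,\omega}$ be the concatenation, over all pairs $(b,a)$ in a fixed order, of the strings $0^{\ell_{d+1}}X_{d+1,\,G_a(\Pi_d^b(\omega))}$.
Then $|X_{d,\omega}|=\ell_d$.
Let $T_\pi$ be the concatenation of $0^{\ell_1}X_{1,\omega}$ over all $\omega$, followed by zeros up to length $N$.
This is possible because $2M\ell_1\le2MW^2\le N$.
The claim about positions is immediate.

A Hadamard codeword is a codeword of half the length followed by itself or by its complement.
So all codewords and their complements need $O(W)$ rules.
The runs of zeros need $O(\lg N)$ rules, and the rest needs $O(DM)$.
The total is at most $n$ if $C_0$ is large enough.

For each $d$, the string $T_\pi$ consists of strings $X_{d,\omega}$ and zeros, with at least $\ell_d$ zeros between consecutive strings $X_{d,\omega}$.
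So a substring of length $k\le\ell_d$ meets at most one of them.
For $k\le W$, taking $d=D+1$ gives at most $2W^2+1=O(M)$ distinct substrings.
For $\ell_{d+1}<k\le\ell_d$ there are at most $2M\ell_d+1=O(Mk)$, and for $k>\ell_1$ there are at most $2M\ell_1+1=O(Mk)$.
Hence $\delta=O(M)$.
\end{proof}

\subsection{Outputs are hard to guess}

\begin{lemma}\label{lem:lists}
Fix for every path $P$ a list $\mathcal L(P)\subseteq[W]$ of at most $2^D$ elements, and say that $P$ is \emph{hit} if $y_\pi(P)\in\mathcal L(P)$.
For a uniformly random input $\pi$, the probability that at least a $2^{-D/8}$ fraction of the paths are hit is at most $2^DW^{-MD/96}$.
\end{lemma}
\begin{proof}
A \emph{$d$-prefix} is a tuple $u=(\omega_1,b_1,a_1,\dots,b_{d-1},a_{d-1})$.
Its \emph{state} is $\omega_d$, and $h(u)$ denotes the first coordinate of $\omega_d$.
Expectations over $u$ are uniform.
We define a set $Y_d$ of states for each layer, show that most of these sets are small with overwhelming probability, and show that few paths are hit when they are.

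\emph{The sets $Y_d$.}
For a $d$-prefix $u$, a bit $b$ and $y\in[W]$, consider the paths that extend $u$ with $b_d=b$.
Let $F_b(u,y)$ be the fraction of them that would be hit if their state just before applying $G_{a_d}$ were $(h(u),y)$.
This number depends only on the lists and on the layers after $d$.
The rest of each path acts on $y$ as a bijection, so $\sum_yF_b(u,y)\le2^D$.
Define
\[
\mu_d(h,y,y')=\E_u\bigl[\mathbf 1_{h(u)=h}\,F_0(u,y)\,F_1(u,y')\bigr].
\]
These numbers sum to at most $4^D$.
Call a triple \emph{heavy} if $\mu_d(h,y,y')\ge4^{-D}/M$.
There are at most $16^DM\le\sqrt W\,M$ heavy triples.
Let $Y_d$ be the set of states $(h,y)$ for which $(h,y,\pi_{d,h}(y))$ is heavy, and call layer $d$ \emph{thick} if $|Y_d|\ge M/16$.

\emph{Few layers are thick.}
Condition on the layers after $d$. This fixes the heavy triples.
A random permutation of $[W]$ takes prescribed values at $k$ given points with probability at most $(W-k)!/W!\le(e/W)^k$.
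The permutations of layer $d$ are independent.
Hence, with $m=M/16$, layer $d$ is thick with probability at most
\[
\binom{\sqrt W\,M}{m}\Bigl(\frac eW\Bigr)^{m}\le\Bigl(\frac{16e^2}{\sqrt W}\Bigr)^{m}\le W^{-M/48}.
\]
Whether a later layer is thick is already determined by the conditioning.
Exposing the layers from $D$ down to $1$, we see that at least $D/2$ of them are thick with probability at most $2^DW^{-MD/96}$.
From now on, fix an input with fewer than $D/2$ thick layers.
It suffices to show that less than a $2^{-D/8}$ fraction of the paths are hit.

\emph{Hit paths rarely branch outside $Y_d$.}
For a $d$-prefix $u$ with state $(h,y)$, put $F_0(u)=F_0(u,y)$ and $F_1(u)=F_1(u,\pi_{d,h}(y))$.
Then $F_b(u)$ is the actual fraction of hit paths among the extensions of $u$ with $b_d=b$.
Call $u$ \emph{light} if its state is not in $Y_d$.
Summing over the at most $M$ states outside $Y_d$ gives $\E_u[\mathbf 1_{u\text{ light}}F_0(u)F_1(u)]\le4^{-D}$.
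By the Cauchy--Schwarz inequality,
\[
\E_u\bigl[\mathbf 1_{u\text{ light}}\min(F_0(u),F_1(u))\bigr]\le2^{-D}.
\]
For every $d$ and every light $d$-prefix $u$, choose a bit $b$ minimizing $F_b(u)$, and discard the hit paths that extend $u$ with $b_d=b$.
In total we discard at most a $D2^{-D}$ fraction of all paths.
Let $\mathcal Q$ be the set of remaining hit paths.
All paths of $\mathcal Q$ that extend a given light $d$-prefix have the same bit $b_d$.

\emph{The set $\mathcal Q$ is small.}
Let $\varphi_d(\omega)$ be the maximum, over the $d$-prefixes with state $\omega$, of the fraction of their extensions that lie in $\mathcal Q$.
Then $\|\varphi_{D+1}\|\le1$, and $\mathcal Q$ contains an $\E\varphi_1\le\|\varphi_1\|$ fraction of all paths.
Fix $d$ and put $\psi=A\varphi_{d+1}$.
We have
\[
\varphi_d(\omega)\le
\begin{cases}
\frac12\bigl(\psi(\omega)+\psi(\Pi_d\omega)\bigr)&\text{if }\omega\in Y_d,\\[2pt]
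\frac12\max\bigl(\psi(\omega),\psi(\Pi_d\omega)\bigr)&\text{if }\omega\notin Y_d.
\end{cases}
\]
So $\varphi_d(\omega)^2\le\frac14\bigl(1+\mathbf 1_{Y_d}(\omega)\bigr)\bigl(\psi(\omega)^2+\psi(\Pi_d\omega)^2\bigr)$.
As $\Pi_d$ is a permutation,
\[
\|\varphi_d\|^2\le\tfrac12\|\psi\|^2+\tfrac14\|\mathbf 1_{Y_d}\psi\|^2+\tfrac14\|\mathbf 1_{\Pi_d(Y_d)}\psi\|^2 .
\]
The right-hand side is always at most $\|\varphi_{d+1}\|^2$.
If layer $d$ is not thick, it is at most $\frac58\|\varphi_{d+1}\|^2$ by~\eqref{eq:exp}.
Hence $\|\varphi_1\|\le(5/8)^{D/4}$.
The fraction of hit paths is therefore at most $D2^{-D}+(5/8)^{D/4}$, which is less than $2^{-D/8}$ for large $D$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lb}}

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
Since $T_\pi[i]=0$ if and only if $\LCE(0,i)>0$, it suffices to consider a data structure that returns single characters of the strings $T_\pi$.
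Let it use $S=n\tau$ cells and $t$ probes.
At least one probe is necessary, so we may assume $\tau\le N$.
We may also assume $t\le D$.
By adding dummy probes, we make every query read exactly $t$ distinct cells.
We consider only the queries $(P,j)$ of Lemma~\ref{lem:hard}.

The \emph{advantage} on an input is the fraction of these queries answered correctly minus the fraction answered incorrectly.
By averaging, we can fix all random choices of the data structure so that the expected advantage on a random input is at least $1/3$.
Then at least a sixth of the inputs have advantage at least $1/6$. Call these inputs \emph{good}.

A \emph{sample} is a set of $s=\lfloor cn\rfloor$ cell addresses together with contents for them, where $c>0$ is a small constant.
There are $2^{O(s\lg N)}$ samples, and $MD\lg W=\Theta(n\lg N)$.
So we can choose $c$ such that the number of samples times $2^DW^{-MD/96}$ is less than $1/6$.

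Put $\alpha=2^{-D/8}$. A sample defines lists as follows.
Let $f_P(j)=(-1)^b$ if the query $(P,j)$, run on the sample, reads only sampled cells and returns $b$, and let $f_P(j)=0$ if it tries to read another cell.
Define
\[
\hat f_P(y)=\E_j\bigl[f_P(j)(-1)^{\langle y,j\rangle}\bigr],\qquad
\mathcal L(P)=\{y:\hat f_P(y)\ge\alpha\}.
\]
By Parseval's identity, $|\mathcal L(P)|\le\alpha^{-2}\le2^D$.

Take a good input $\pi$, and sample $s$ cells of its data structure uniformly at random.
Every query has all its probes in the sample with the same probability
\[
p\ge\Bigl(\frac{s-t}{S}\Bigr)^t\ge\Bigl(\frac{s}{2S}\Bigr)^t.
\]
The expected value of $\E_P\,\hat f_P(y_\pi(P))$ is $p$ times the advantage, so for some sample this quantity is at least $p/6$.
Suppose that $p\ge12\alpha$.
As $\hat f_P\le1$, the lists of this sample then make at least an $\alpha$ fraction of the paths hit under $\pi$.
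So every good input has such a sample.
By Lemma~\ref{lem:lists} and the choice of $c$, fewer than a sixth of the inputs have one, a contradiction.

Therefore $p<12\alpha$, which gives $(2S/s)^t>2^{D/8}/12$.
Since $2S/s=O(\tau)$ and $D=\Theta(\lg N)$, we conclude that $t=\Omega(\lg N/\lg\tau)$.
\end{proof}

\end{document}
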